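\documentclass[runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,etoolbox,enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rent}{rent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\AtEndEnvironment{proof}{\qed}

\title{Groupwise Reconnection for Single-Sink Buy-at-Bulk Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subtitle{A Tight Approximation Threshold for Economies of Scale}
\titlerunning{Groupwise Reconnection for Buy-at-Bulk Trees}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
In single-sink buy-at-bulk network design, weighted terminals are joined to a root by a
tree, and each edge is charged a concave function of the weight it carries. We give a
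deterministic polynomial-time $(1/a+\eps)$-approximation for the power costs $x^a$,
$0<a<1$, in arbitrary graphs. For square-root costs the factor is $2+\eps$, where the best
previous guarantee was $20.41$.

More generally, for cost functions whose economies of scale persist at all volumes, the
factor is $\Gamma(f)+\eps$, where $\Gamma(f)=\sup_x f(x)^{-1}\int_0^x f(y)\,dy/y$. The cost
function may vary from edge to edge, and the two directions of an edge may differ in cost
by any constant factor. On networks with such bounded asymmetry we prove that $\Gamma(f)$ is
the exact approximation threshold for each of these functions, unless
$\mathrm P=\mathrm{NP}$. In undirected graphs, the factor $1/a$ is optimal to first order
as $a\to1$, and every exponent admits an expected factor of $3.94$.
\end{abstract}

\section{Introduction}

The \textsc{Single-Sink Buy-at-Bulk Problem}~\cite{Salman} models networks in which capacity
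becomes cheaper per unit as more of it is installed. Terminals send their weights to a root,
and an edge $e$ that carries weight $x$ costs $c(e)f(x)$ for a concave function $f$. The
model goes back to Gilbert~\cite{Gilbert}. Its standard example is the power cost
$f(x)=x^a$, which is used for pipelines and drainage networks and underlies the theory of
branched transport~\cite{BCM}. A constant $f$ gives the \textsc{Steiner Tree Problem}, and
$f(x)=1+x$ gives the \textsc{Uniform Cost-Distance Steiner Tree Problem}.

Small approximation factors are known for these last two functions. For Steiner trees, the
factor $\ln4+\eps$ of Byrka et al.~\cite{BGRS} was recently lowered to $1.288$ by Li, Zeng,
Zhang, and Zhang~\cite{LZZZ}. For uniform cost-distance trees, Perner~\cite{Perner} obtained
$2.041$ from a $(\ln4+\eps)$-approximate Steiner tree. His algorithm rounds the weights into
packets of equal size, called gates, and routes them to the root in pairs. He points out
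that larger groups are hard to handle, since choosing them is not a matching problem.

Much weaker bounds are known for power costs. The first constant factor for general concave
$f$ is due to Guha, Meyerson, and Munagala~\cite{GMM}. A series of improvements,
including~\cite{Talwar,GKPR}, led to the factor $20.41$ of Grandoni and
Rothvo\ss~\cite{GR}. We know of no better guarantee for $x^a$ in general graphs. If every
edge has its own concave function, the problem is essentially the two-metric Cost-Distance
Problem, for which Meyerson, Munagala, and Plotkin~\cite{MMP} gave an
$O(\log|T|)$-approximation. Under a standard complexity assumption this version has no
constant-factor approximation~\cite{CGNS}, and its natural relaxation has a logarithmic
integrality gap~\cite{GH}.

The combinatorial algorithms for these problems gather the weight into ever larger packets,
and they lose a constant factor in each stage. We show that almost all of this loss can be
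avoided when the economies of scale are present at every volume. The part that remains is
the same as in a set cover problem with concave costs, and we determine it exactly.

\subsection{Problem setting and notation}

A \emph{cost function} is a concave nondecreasing function $f:\R_{\ge0}\to\R_{\ge0}$ with
$f(0)=0$. Such a function is subadditive, and $f(x)/x$ is nonincreasing.

\begin{definition}[Single-Sink Buy-at-Bulk Problem]
We are given a connected graph $G=(V,E)$, a root $r$, terminals $T\subseteq V\setminus\{r\}$,
and rational weights $w(t)>0$ for $t\in T$. Each edge consists of two opposite arcs, and each
arc $e$ has a cost function $f_e$. In a tree $A$ containing $T\cup\{r\}$, identify every edge
with its arc towards $r$, and let $W_e$ be the total terminal weight below $e$. We seek a
tree that minimizes
\[
  \cost(A)=\sum_{e\in E(A)}f_e(W_e).
\]
\end{definition}

The instance has \emph{asymmetry at most $\Delta$} if $f_{(u,v)}\le\Delta f_{(v,u)}$ for all
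arcs. It is \emph{undirected} if this holds with $\Delta=1$. It is \emph{uniform with cost
function $f$} if $f_e=c(e)f$ for arc lengths $c(e)\ge0$.

\begin{definition}[Regular costs]
For $\Gamma,B\ge1$, a cost function $f$ is \emph{$(\Gamma,B)$-regular} if for all $x>0$,
\begin{equation}\label{eq:regular}
  \int_0^x\frac{f(y)}y\,dy\le\Gamma f(x)
  \qquad\text{and}\qquad
  x\int_x^\infty\frac{f(y)}{y^2}\,dy\le Bf(x).
\end{equation}
It is \emph{regular} if this holds for some finite $\Gamma$ and $B$. For $f\neq0$, let
$\Gamma(f)\in[1,\infty]$ be the least $\Gamma$ that satisfies the first inequality.
\end{definition}

The first inequality says that $f$ is not almost constant over a long range of volumes. The
second says that it is not almost linear over a long range. If $f(x)/x^a$ is nondecreasing
and $f(x)/x^b$ is nonincreasing for some $0<a\le b<1$, then $f$ is
$(1/a,1/(1-b))$-regular. In particular, $\Gamma(x^a)=1/a$.

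We fix an optimal tree $A^*$ whose non-root leaves are terminals, and we write $\OPT$ for its
cost. Set $w(v)=0$ for $v\notin T$ and $W=\sum_vw(v)$. Rescaling the argument of the cost
functions preserves \eqref{eq:regular}, so we assume that all weights are integers, encoded
in binary. We also assume that $f_e$ has rational values at rational points and can be
evaluated in polynomial time. For $x^a$ one may use a lower envelope of rounded tangents,
which changes $\Gamma$, $B$, and all costs by a factor arbitrarily close to~$1$.

It suffices to compute a nonnegative \emph{flow} $x$ with net outflow $w(v)$ at every
$v\ne r$, whose cost is $\sum_ef_e(x_e)$. Indeed, flow on a directed cycle can be removed.
Along any other cycle of the support the cost is concave, so in one of the two directions we
can shift flow until an arc becomes empty without increasing the cost. Repeating this yields
a tree.

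\subsection{Our contributions}

\begin{enumerate}[label=\textbf{\arabic*.},leftmargin=*]
\item \textbf{Main contribution: an algorithm for regular costs.}

\begin{theorem}[Approximation guarantee]\label{thm:main}
Fix $\Gamma,B,\Delta\ge1$ and $\eps>0$. There is a deterministic polynomial-time
$(\Gamma+\eps)$-approximation for instances of asymmetry at most $\Delta$ in which all cost
functions are $(\Gamma,B)$-regular.
\end{theorem}

The constants $B$ and $\Delta$ affect only the running time. The factor is $2+\eps$ for
$\sqrt x$ and $4/3+\eps$ for $x^{3/4}$. Uniformity is not needed: if every edge has its own
exponent in $[a,b]\subset(0,1)$, the factor is still $1/a+\eps$.

\item \textbf{Matching lower bounds.}

\begin{theorem}[Hardness of approximation]\label{thm:hard}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For every cost function $f\ne0$ and every $1\le\alpha<\Gamma(f)$, there is a constant
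  $\Delta$ such that uniform instances with cost function $f$ and asymmetry at most $\Delta$
  are NP-hard to approximate within $\alpha$.
\item For every $\xi\in(0,1)$ there is an $a_0<1$ such that, for all $a\in(a_0,1)$, undirected
  uniform instances with cost function $x^a$ are NP-hard to approximate within
  $1+(1-\xi)(1/a-1)$.
\end{enumerate}
\end{theorem}

Hence, for every regular $f$, the approximation threshold on networks of bounded asymmetry is
exactly $\Gamma(f)$.

\item \textbf{Small exponents and the Cable-Trench Problem.}

In undirected graphs a second algorithm takes over when $1/a$ is large.

\begin{theorem}[All power costs]\label{thm:power}
For every fixed $a\in(0,1)$, undirected uniform instances with cost function $x^a$ have a
randomized algorithm with expected approximation factor $3.94$ and polynomial expected
running time.
\end{theorem}

Section~\ref{sec:ct} applies our grouping step to the Cable-Trench Problem. When cable and
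trench have the same unit price, the factor is $73/60+\eps$.
\end{enumerate}

The results have two limits. The function $1+x$ is not regular, and we do not improve the
worst-case factor for uniform cost-distance trees or for arbitrary concave costs. Also, the
degree of the polynomial in Theorem~\ref{thm:main} is a very large constant.

Several ingredients come from earlier work. Gathering weight in stages, with redistribution
along a tree, is the framework of~\cite{GMM,GKPR}. Gates, their transportation cost, and the
cutting of a depth-first order at a random offset follow Perner~\cite{Perner} and tour
partitioning~\cite{HR}. Li et al.~\cite{LZZZ} use shifted \emph{length} scales to reduce
Steiner Tree to covering by groups of bounded size; we shift \emph{weight} scales. Our local
search is that of Gupta, Lee, and Li~\cite{GLL} for set cover, which was inspired
by~\cite{TZ} and uses Rosenthal's potential~\cite{Rosenthal}. A discrete form of $\Gamma(f)$
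appears in the work of Cardinal and Dumeunier~\cite{CD} on set cover with concave costs. The
lower bounds use Feige's set systems~\cite{Feige} in the manner of~\cite{FLT,CFJ}. The main
new step is to chain the stages so that their losses sum to an $\eps$-fraction of the
optimum.

Sections~\ref{sec:overview} to~\ref{sec:final} present the algorithm and its analysis, and
Section~\ref{sec:lower} proves the lower bounds.

\section{Algorithmic overview}\label{sec:overview}

We may assume that $\eps\le1$ and that $\eps$ and $\Gamma$ are rational. Set
\begin{equation}\label{eq:parameters}
  \delta:=\frac{\eps}{3\Gamma},\qquad
  m:=\left\lceil\frac{123\,\Delta\,\Gamma(\Gamma+B)}{\eps}\right\rceil,\qquad
  k:=2^m.
\end{equation}
Then $\delta\le1/3$ and $\ln k\ge8B$.

The algorithm moves the weight through the graph in phases. Its state is a
\emph{distribution} $\mu:V\to\R_{\ge0}$ of total weight $W$. We call $\mu$
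\emph{$q$-integral} if $\mu(v)$ is a multiple of $q$ for all $v\ne r$. We then say that
$\mu(v)/q$ \emph{gates} of capacity $q$ are located at $v$. One phase turns a $q$-integral
distribution into a $Q$-integral one, where $Q=kq$. It builds a cheap tree, called the core,
routes gates to the core in groups of at most $k$, and forms the new gates along the core.

\subsection{Cores and grouped routings}

For $q>0$, give the edge $\{u,v\}$ and both of its arcs the length
\[
  \ell_q(\{u,v\}):=\max\{f_{(u,v)}(q),f_{(v,u)}(q)\},
\]
and let $d_q$ be the resulting shortest-path distance. For a tree $R$ containing $r$, put
\[
  \rent_Q(R):=\frac1Q\sum_{t\in T}w(t)\,d_Q(t,V(R)).
\]
Minimizing $\ell_Q(R)+\rent_Q(R)$ is the single-sink rent-or-buy problem. Swamy and
Kumar~\cite{SK} give a deterministic polynomial-time approximation for it with factor less
than $5$, for arbitrary demands. We call its output the \emph{core} at scale $Q$.

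\begin{definition}[Grouped routing]
Let $X$ be a set of items located at vertices, let $R$ be a tree, and let $g_e$ be a cost
function for every arc $e$. A \emph{grouped routing} $\K$ partitions $X$ into groups of at
most $k$ items and gives each item a directed path from its location to $V(R)$. If $n_e(K)$
paths of the group $K$ use the arc $e$, then the \emph{value} and the \emph{potential} of
$\K$ are
\[
  \val(\K):=\sum_{K\in\K}\sum_eg_e(n_e(K)),\qquad
  \Phi(\K):=\sum_{K\in\K}\sum_e\varphi_e(n_e(K)),
\]
where $\varphi_e(n):=\sum_{i=1}^ng_e(i)/i$. Let $\Phi^*$ be the least potential of a grouped
routing.
\end{definition}

In the phase from $q$ to $Q$, the items are gates and we use
\begin{equation}\label{eq:g}
  g_e(n):=f_e(nq)+\frac{2n}k\,\ell_Q(e).
\end{equation}
The first term is the true cost of moving $n$ gates together. The second is a surcharge,
which we explain below.

\begin{algorithm}[ht]
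\small
\caption{Groupwise reconnection}\label{alg:main}
\DontPrintSemicolon
\For{$s=0,\dots,m-1$}{
  $q\gets2^{-s}$ and $\mu\gets w$\;
  \While{$q\le W$}{
    Set $Q\gets kq$ and compute the core $R$ at scale $Q$\;
    At each $v\ne r$, declare $(\mu(v)/q)\bmod k$ of the gates \emph{active}\;
    Compute a grouped routing of the active gates to $R$ for the costs \eqref{eq:g} by
      Lemma~\ref{lem:local}, and move these gates along their paths\;
    Process $R$ from the leaves to the root: each $v\ne r$ passes its current weight modulo
      $Q$ to its parent\;
    Let $\mu$ be the resulting distribution and set $q\gets Q$\;
  }
  Let $x^s$ be the sum of all movements made for this value of $s$\;
}
\Return{\textup{the cheapest flow $x^s$, converted into a tree}}\;
\end{algorithm}

The initial distribution is $2^{-s}$-integral because the weights are integers. In a phase,
the inactive weight at each $v\ne r$ is a multiple of $Q$. The active weight reaches $R$, and
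the pass over $R$ leaves multiples of $Q$ at its non-root vertices. So the new distribution
is $Q$-integral. Once $q>W$, all weight is at the root, and $x^s$ is a feasible flow.

\subsection{Motivation}

\textit{Why is the core cheap?}
At scale $Q$, an edge of $A^*$ contributes little to the rent-or-buy optimum if its load is
much smaller or much larger than $Q$. For regular costs, the rent-or-buy optima of all scales
$2^i$ together cost $O(\OPT)$. We build a core only at every $m$-th scale.

\textit{Why is there a surcharge?}
A phase might save cost by leaving gates in places that are bad for later phases. We measure
this damage by the cost of transporting the gates back to the terminals. The surcharge makes
each phase pay for the damage in advance. It is small for the routing that we derive from
$A^*$, so it hardly affects the bound.

\textit{Where does $\Gamma$ come from?}
Local search finds a routing whose value is about the least potential. The potential of an
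arc is a Riemann sum for the first integral in \eqref{eq:regular}.

\section{Analysis: Gates at different scales}\label{sec:scales}

\subsection{The cost of one scale}

From now on, $W_e$ refers to the optimal tree $A^*$. Define
\[
  L_q:=\sum_{e\in E(A^*)}\ell_q(e)\min\{1,W_e/q\}.
\]
The edges of $A^*$ with $W_e\ge Q$, together with $r$, form a tree. Connecting the terminals
to it along $A^*$ shows that its rent-or-buy objective is at most $L_Q$. Hence the core $R$ at
scale $Q$ satisfies
\begin{equation}\label{eq:core}
  \ell_Q(R)+\rent_Q(R)\le5L_Q.
\end{equation}

\begin{lemma}[Sum over all scales]\label{lem:sum}
We have $\sum_{i\in\mathbb Z}L_{2^i}\le2\Delta(\Gamma+B)\OPT$.
\end{lemma}
\begin{proof}
Let $f$ be $(\Gamma,B)$-regular and let $x>0$. Since $f(y)/y$ is nonincreasing and $f$ is
nondecreasing,
\[
  f(2^i)\le2\int_{2^{i-1}}^{2^i}\frac{f(y)}y\,dy
  \qquad\text{and}\qquad
  \frac{f(2^i)}{2^i}\le2\int_{2^i}^{2^{i+1}}\frac{f(y)}{y^2}\,dy.
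\]
Use the first bound when $2^i\le x$ and the second when $2^i>x$. By \eqref{eq:regular},
\[
  \sum_{i\in\mathbb Z}f(2^i)\min\{1,x/2^i\}\le2(\Gamma+B)f(x).
\]
Now apply this with $f=f_e$ and $x=W_e$ for every edge of $A^*$, and use
$\ell_q(e)\le\Delta f_e(q)$.
\end{proof}

\subsection{Transporting gates back to the terminals}

\begin{definition}[Return cost]
A \emph{return plan} for a distribution $\mu$ is a matrix $p\in\R_{\ge0}^{V\times T}$ with row
sums $\mu(v)$ and column sums $w(t)$. The \emph{return cost} at scale $q$ is
\[
  \Tr_q(\mu):=\frac1q\min_p\sum_{v,t}p_{v,t}\,d_q(v,t).
\]
\end{definition}

\begin{lemma}[Change of the return cost]\label{lem:return}
Let $Q=kq$, and suppose that sending $x_e\ge0$ units along each arc $e$ changes the
distribution $\mu$ into $\mu'$. Then
\[
  \Tr_Q(\mu')\le\frac18\Tr_q(\mu)+\frac1Q\sum_ex_e\,\ell_Q(e).
\]
\end{lemma}
\begin{proof}
The distance $d_Q$ is symmetric. Reversing a path decomposition of $x$ therefore transports
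$\mu'$ to $\mu$ at $d_Q$-cost at most $\sum_ex_e\ell_Q(e)$. By the triangle inequality for
transportation costs, it remains to show $\Tr_Q(\mu)\le\Tr_q(\mu)/8$. For every arc,
\eqref{eq:regular} gives
\[
  B\,\frac{f_e(q)}q\ \ge\ \int_q^Q\frac{f_e(y)}y\,\frac{dy}y\ \ge\ \frac{f_e(Q)}Q\ln k.
\]
As $\ln k\ge8B$, we obtain $d_Q/Q\le d_q/(8q)$.
\end{proof}

\section{Analysis: Groupwise reconnection}\label{sec:groups}

\subsection{Finding the groups}

The increments $g_e(i)/i$ of $\varphi_e$ are nonnegative and nonincreasing. Thus $\varphi_e$
is nondecreasing, concave, and subadditive. The next lemma is the argument of~\cite{GLL},
with the potential applied to each arc separately.

\begin{lemma}[Local search]\label{lem:local}
For fixed $k$ and $\delta>0$ and arbitrary cost functions $g_e$, a grouped routing $\K$ with
$\val(\K)\le(1+\delta)\Phi^*$ can be computed in polynomial time.
\end{lemma}
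\begin{proof}
Let $N=|X|\ge1$. For $S\subseteq X$ with $|S|\le k$, let $\Phi_S$ be the least potential of
$S$ as a single group. After contracting $R$, this is an uncapacitated concave-cost flow
problem with at most $k$ unit sources and one sink. It has an optimal solution supported on a
tree, and the dynamic program of Erickson, Monma, and Veinott~\cite{EMV} finds one in time
$3^k$ times a polynomial.

The \emph{move} for $S$ deletes the items of $S$ from their groups and adds $S$ as a new group
of potential $\Phi_S$. All other paths stay as they are. We start with optimally routed
singletons. We then perform moves as long as some move lowers the potential by more than
$\delta\val(\K)/((1+\delta)N)$.

Consider the final routing $\K$. If the item $\gamma$ lies in the group $K$ and uses the path
$P$, define its share by
\[
  \pi(\gamma):=\sum_{e\in P}\frac{g_e(n_e(K))}{n_e(K)}.
\]
The shares sum to $\val(\K)$. Since $\varphi_e(n)-\varphi_e(n-j)\ge j\,g_e(n)/n$, the move for
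$S$ lowers the potential by at least $\sum_{\gamma\in S}\pi(\gamma)-\Phi_S$. Sum this over the
at most $N$ groups $S$ of a routing of potential $\Phi^*$. None of these moves is performed,
so
\[
  \val(\K)-\Phi^*\le\frac{\delta}{1+\delta}\val(\K),
\]
which is the claimed bound.

The potential of an optimally routed singleton is at most that of any group containing it.
Hence the initial potential is at most $k\Phi^*$. Moreover $\Phi(\K)\le k\val(\K)$, so every
move multiplies the potential by at most $1-\delta/((1+\delta)Nk)$. The number of moves is
therefore $O(N)$ for fixed $k$ and $\delta$, and each is found by testing $O(N^k)$ sets.
\end{proof}

\subsection{A routing of small potential}

Fix a phase with scales $q$ and $Q=kq$, initial distribution $\mu$, and core $R$. The part of
the optimum that belongs to this phase is
\[
  M_q:=\sum_{e\in E(A^*)}\min\Bigl\{\frac{W_e}qf_e(q),\ f_e(W_e),\ f_e(Q)\Bigr\}.
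\]
We have $f_e(iq)/i\le\int_{(i-1)q}^{iq}f_e(y)\,dy/y$. For the costs \eqref{eq:g} and
$0\le n\le k$, regularity thus gives
\begin{equation}\label{eq:phi}
  \varphi_e(n)\le\Gamma f_e(nq)+\frac{2n}k\ell_Q(e)\le3\Gamma\ell_Q(e).
\end{equation}
The proof of Lemma~\ref{lem:return} shows $\ell_Q(e)/k\le\ell_q(e)/8$. For a single gate we
therefore have the better bound
\begin{equation}\label{eq:phi1}
  \varphi_e(1)=g_e(1)\le\tfrac54\ell_q(e).
\end{equation}

\begin{proposition}[Groups from an optimal tree]\label{prop:groups}
The active gates satisfy
\[
  \Phi^*\le\tfrac54\Tr_q(\mu)+\Gamma M_q+14\Gamma L_Q+3\Gamma\rent_Q(R).
\]
\end{proposition}
\begin{proof}
We construct a random routing. Let $p$ be an optimal return plan for $\mu$ at scale $q$. Each
active gate $\gamma$, located at $v$, chooses a terminal $t(\gamma)$, where $t$ has
probability $p_{v,t}/\mu(v)$. At most $\mu(v)/q$ gates at $v$ are active. Hence the expected
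number of gates that choose $t$ is at most $w(t)/q$.

List the active gates by a depth-first order of their chosen terminals in $A^*$. Pick
$\theta\in\{0,\dots,k-1\}$ uniformly, and cut the list after every position congruent to
$\theta$ modulo $k$. The resulting blocks are our groups. A block is \emph{full} if it has
$k$ gates; only the first and the last block can be smaller. The \emph{hub} of a full block is
$t(\gamma)$ for a uniformly random member $\gamma$. The hub of any other block is $r$.

Each gate travels in three steps. It follows a $d_q$-shortest path to $t(\gamma)$, then the
path in $A^*$ to its hub, and then a $d_Q$-shortest path from the hub to $V(R)$ that is common
to its block. Since $\varphi_e$ is subadditive, we may bound the steps separately. Since it
is nondecreasing, shortening the resulting walks to paths does no harm.

\emph{Step 1: To the chosen terminals.}
We charge every gate on its own. By \eqref{eq:phi1}, the expected contribution is at most
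$\frac54\Tr_q(\mu)$.

\emph{Step 2: To the hubs.}
Condition on the chosen terminals, and fix an edge $e$ of $A^*$. The gates whose terminals lie
below $e$ form an interval $I$ of the list. Let $n=|I|$. If $n=0$, no gate uses this edge, so
assume $n\ge1$.

A block disjoint from $I$ does not use the edge, and neither does a full block contained in
$I$. Every other block contains the first or the last position of $I$. So at most two blocks
use the edge. Each uses it in one direction only, namely towards its hub. By \eqref{eq:phi},
they contribute at most $6\Gamma\ell_Q(e)$.

Call $e$ \emph{intact} if $I$ lies in a single block whose hub is not below $e$. In that case
$n\le k$, and exactly $n$ gates cross $e$, all in one group and towards the root. The
probability that $I$ is cut is at most $(n-1)/k$. If it is not cut, the hub of its block lies
below $e$ with probability at most $n/k$. So $e$ fails to be intact with probability at most
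$2\min\{1,n/k\}$. By \eqref{eq:phi}, the expected contribution of the edge is at most
\begin{align*}
  &\varphi_e(\min\{n,k\})+12\Gamma\ell_Q(e)\min\{1,n/k\}\\
  &\qquad\le\Gamma\min\{nf_e(q),f_e(nq),f_e(Q)\}+14\Gamma\ell_Q(e)\min\{1,n/k\}.
\end{align*}
We could insert the term $nf_e(q)$ because $f_e(nq)\le nf_e(q)$ for integers $n\ge0$. The last
line is concave and nondecreasing in the real variable $n\ge0$, and $\E[n]\le W_e/q$. By
Jensen's inequality, the expected contribution of Step~2 over all edges is at most
$\Gamma M_q+14\Gamma L_Q$.

\emph{Step 3: To the core.}
Only full blocks move, since $r\in V(R)$. By \eqref{eq:phi}, a block with hub $h$ contributes
at most $3\Gamma d_Q(h,V(R))$. The hub comes from a uniformly random member, so the expected
total is at most
\[
  \frac{3\Gamma}k\,\E\Bigl[\sum_\gamma d_Q(t(\gamma),V(R))\Bigr]
  \le\frac{3\Gamma}k\sum_{t\in T}\frac{w(t)}q\,d_Q(t,V(R))=3\Gamma\rent_Q(R).
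\]
Adding the three bounds proves the proposition.
\end{proof}

\section{Analysis: Final approximation guarantees}\label{sec:final}

\subsection{Combining the phases}

\begin{lemma}[Amortized cost of a phase]\label{lem:phase}
Suppose that a phase changes $\mu$ into $\mu'$ by a flow of cost $C$. Then
\[
  C+2\Tr_Q(\mu')\le2\Tr_q(\mu)+(1+\delta)\Gamma M_q+39\Gamma L_Q.
\]
\end{lemma}
\begin{proof}
Let $\K$ be the computed routing. The pass over $R$ sends less than $Q$ over each of its
edges. Subadditivity and Lemma~\ref{lem:return} give
\begin{align*}
  C&\le\sum_{K\in\K}\sum_ef_e(n_e(K)q)+\ell_Q(R),\\
  \Tr_Q(\mu')&\le\frac18\Tr_q(\mu)+\sum_{K\in\K}\sum_e\frac{n_e(K)}k\ell_Q(e)+\ell_Q(R).
\end{align*}
By the choice of the surcharge in \eqref{eq:g},
\[
  C+2\Tr_Q(\mu')\le\val(\K)+\tfrac14\Tr_q(\mu)+3\ell_Q(R).
\]
We apply Lemma~\ref{lem:local} and Proposition~\ref{prop:groups} and use $1+\delta\le4/3$.
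The right-hand side is then at most
\[
  \tfrac{23}{12}\Tr_q(\mu)+(1+\delta)\Gamma M_q+\tfrac{56}3\Gamma L_Q
  +4\Gamma\bigl(\ell_Q(R)+\rent_Q(R)\bigr).
\]
By \eqref{eq:core}, the last term is at most $20\Gamma L_Q$.
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
Fix $s$, let $q_j=2^{jm-s}$, and let the phases be $j=0,\dots,J-1$. Put
$\Lambda_s:=\sum_{j=0}^JL_{q_j}$. The initial return cost is zero, so summing
Lemma~\ref{lem:phase} and using subadditivity yields
\[
  \cost(x^s)\le(1+\delta)\Gamma\sum_{j=0}^{J-1}M_{q_j}+39\Gamma\Lambda_s.
\]
Consider the term of an edge $e$ in $M_{q_j}$. If $q_{j+1}\le W_e$, it is at most
$f_e(q_{j+1})$ and hence at most the term of $e$ in $L_{q_{j+1}}$. If $q_j>W_e$, it is at most
$W_ef_e(q_j)/q_j$ and hence at most the term of $e$ in $L_{q_j}$. No scale is charged twice
for $e$. At most one phase has $q_j\le W_e<q_{j+1}$, and there the term is at most $f_e(W_e)$.
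Therefore $\sum_jM_{q_j}\le\OPT+\Lambda_s$, and
\[
  \cost(x^s)\le(1+\delta)\Gamma\OPT+41\Gamma\Lambda_s.
\]
Different values of $s$ use disjoint sets of powers of two. By Lemma~\ref{lem:sum}, some $s$
has $\Lambda_s\le2\Delta(\Gamma+B)\OPT/m$. With \eqref{eq:parameters}, this $s$ satisfies
\[
  \cost(x^s)\le\Bigl(\Gamma+\frac\eps3+\frac{2\eps}3\Bigr)\OPT.
\]
For each $s$ there are $O(1+\log W)$ phases, and each has fewer than $k|V|$ active gates. The
inactive gates are never listed. So the running time is polynomial.
\end{proof}

\subsection{Small exponents}

For small $a$, it is better to iterate the gate construction on Steiner trees. We use the
following fact from~\cite[Section~2.1 and Lemma~1]{Perner}. Given a rooted tree with terminal
weights and a capacity $Q$, one can randomly round the weights to nonnegative multiples of
$Q$ so that every weight keeps its expectation, and the total weight below any edge changes
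by at most $Q/2$ in expected absolute value.

\begin{proposition}[Iterated gates]\label{prop:steiner}
Suppose that Steiner Tree has an $\omega$-approximation. For all fixed $a\in(0,1)$ and
$\eps>0$, undirected uniform instances with cost function $x^a$ have a randomized
approximation with expected factor $\omega\,\ee\,2^{-a}/(1-a)+\eps$ and polynomial expected
running time.
\end{proposition}
\begin{proof}
Let $\kappa=\ee^{1/a}$, choose $u\in[0,1)$ uniformly, and set $q_j=\kappa^{j-u}$ and $w_0=w$.
While $w_j\ne0$, compute an $\omega$-approximate Steiner tree $A_j$ on $r$ and the support of
$w_j$. Round $w_j$ on $A_j$ with capacity $q_{j+1}$ to obtain $w_{j+1}$. We realize this
change by a flow in $A_j$, where the root absorbs or supplies the difference. By Jensen's
inequality, its expected cost is at most $(q_{j+1}/2)^ac(A_j)=\ee\,2^{-a}q_j^a\,c(A_j)$. The
sum of all these flows is feasible.

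Fix $u$. We have $\E[w_j]=w$, and every positive value of $w_j$ is at least $q_j$. By Markov's
inequality, $w_j$ has positive weight below an edge $e$ of $A^*$ with probability at most
$\min\{1,W_e/q_j\}$. Hence
\[
  \E[c(A_j)]\le\omega\sum_{e\in E(A^*)}c(e)\min\{1,W_e/q_j\}.
\]
Averaging over $u$ gives, for every $x>0$,
\[
  \E_u\Bigl[\sum_{j\ge0}q_j^a\min\{1,x/q_j\}\Bigr]
  \le\frac1{\ln\kappa}\int_0^\infty q^a\min\{1,x/q\}\frac{dq}q=\frac{x^a}{1-a}.
\]
This proves the bound on the cost; using rational approximations of the $q_j$ costs the
additional $\eps$. Finally, $\Pr[w_j\ne0]\le W/q_j$, so the number of rounds has a geometric
tail beyond $O(1+\log W)$.
\end{proof}

\begin{proof}[of Theorem~\ref{thm:power}]
For $a\ge0.254$, use Theorem~\ref{thm:main} and $1/a<3.938$. For $a<0.254$, use
Proposition~\ref{prop:steiner} with $\omega=1.288$~\cite[Theorem~1.1]{LZZZ}. The function
$2^{-a}/(1-a)$ is increasing, and $1.288\,\ee\,2^{-0.254}/0.746<3.936$.
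\end{proof}

With $\omega=\ln4+\eps$ from~\cite{BGRS} and the breakpoint $a=0.239$, the same proof gives
the factor $4.2$.

\section{Lower bounds for the approximation factor}\label{sec:lower}

Both reductions start from the following form of Feige's theorem~\cite{Feige,FLT}. We need
bounded set sizes and frequencies, so Appendix~\ref{app:sets} includes a proof.

\begin{lemma}[Hard set systems]\label{lem:sets}
For all $b\ge1$ and $\eps>0$ there is a constant $D$ with the following property. Consider
set systems on $\tau d$ elements in which all sets have the same size $d\le D$, and each
element lies in at least one and at most $D$ sets. It is NP-hard to distinguish between:
\begin{description}
\item[Yes:] Some $\tau$ sets partition the elements.
\item[No:] For all $j\le b\tau$, any $j$ sets leave at least a fraction $\ee^{-j/\tau}-\eps$
  of the elements uncovered.
\end{description}
\end{lemma}

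An \emph{assignment} sends every element to a set that contains it. The \emph{load}
$y_S\in[0,1]$ is the number of elements sent to $S$, divided by $d$. Thus $\sum_Sy_S=\tau$.

\begin{lemma}[Loads in a no-instance]\label{lem:loads}
In a no-instance, every assignment and every $\theta\in[1/b,1]$ satisfy
\[
  \sum_S\min\{y_S,\theta\}\ge\tau\Bigl(\theta+\theta\ln\frac1\theta-\eps\Bigr)
  =\tau\Bigl(\int_0^1\frac{\min\{y,\theta\}}y\,dy-\eps\Bigr).
\]
\end{lemma}
\begin{proof}
Suppose that $z\tau$ sets have load greater than $\theta$. Then $z\le1/\theta\le b$. The
elements that these sets do not cover are assigned to sets of load at most $\theta$. So the
sum is at least $\tau(z\theta+\ee^{-z}-\eps)$, which is smallest for $z=\ln(1/\theta)$.
\end{proof}

\begin{proof}[of Theorem~\ref{thm:hard}]
In both parts, the graph has a terminal for each element and a vertex for each set. A set is
adjacent to its elements and to the root. We call a tree \emph{flat} if all its set vertices
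are children of the root. A flat tree defines an assignment.

\textbf{Bounded asymmetry.}
Choose a rational $x>0$ such that $F(y):=f(xy)/f(x)$ satisfies $\int_0^1F(y)\,dy/y>\alpha$.
Let $F_b\le F$ be the linear interpolation of $F$ at $0,1/b,\dots,1$. As $b$ runs through the
powers of two, $F_b$ increases to $F$ on $(0,1]$. By monotone convergence, we can fix $b$
with
\[
  I:=\int_0^1\frac{F_b(y)}y\,dy>\alpha.
\]
Since $F_b$ is concave and nondecreasing, $F_b(y)=\sum_{i=1}^b\beta_i\min\{y,i/b\}$ with
$\beta_i\ge0$ and $\sum_i\beta_i=bF(1/b)\le b$. Choose a rational $\eps\in(0,1)$ with
$I-b\eps>\alpha(1+\eps)$, and apply Lemma~\ref{lem:sets}.

Give every terminal the weight $x/d$. Arcs from an element to a set have length $\eps/D$, and
all other arcs have length $1$. The asymmetry is the constant $D/\eps$. In a yes-instance,
the partition gives a tree of cost at most $(1+\eps)\tau f(x)$.

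Now consider a no-instance. If a set vertex has an element as its parent, we can attach it to
the root instead. Its own arc costs the same as before, and no other load increases. So some
optimal tree is flat. By Lemma~\ref{lem:loads}, its root edges alone cost
\[
  f(x)\sum_SF(y_S)\ge f(x)\sum_{i=1}^b\beta_i\sum_S\min\{y_S,i/b\}\ge\tau f(x)(I-b\eps).
\]
This exceeds $\alpha(1+\eps)\tau f(x)$, which proves (i).

\textbf{Undirected graphs.}
Choose first $b$ and then $\eps$ such that
$\int_{1/b}^1(\ln(1/\theta)-\eps/\theta)\,d\theta\ge1-\xi/2$, and apply
Lemma~\ref{lem:sets}. The constant $D$ does not depend on $a$. Put $\eta=1-a$ and $Z=D+D^2$,
and choose a rational $\lambda$ with
\[
  \eta(1+\ln Z)<\lambda\le\eta(2+\ln Z).
\]
Give every terminal the weight $1/d$. Edges between elements and sets have length $\lambda$,
and root edges have length $1$.

We claim that an optimal tree without edges of load zero is flat. Otherwise some child $S_0$
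of the root has a grandchild. Let $S$ be its grandchild of largest load $y\ge1/D$, and let $Y$
be the load of $S_0$. There are at most $D^2$ grandchildren, so $Y\le1+D^2y\le Zy$. Attach $S$
to the root instead. The new edge costs $y^a$ and the deleted edge cost $\lambda y^a$. On the
root edge of $S_0$ we save
\[
  Y^a-(Y-y)^a\ge ayY^{a-1}\ge aZ^{-\eta}y^a\ge(1-\eta-\eta\ln Z)\,y^a>(1-\lambda)y^a.
\]
No other load increases, so the cost drops. This contradiction proves the claim.

A flat tree costs $\tau\lambda d^\eta+\sum_Sy_S^a$. In a yes-instance, the optimum is thus at
most $\tau(1+\lambda d^\eta)$. For $y\in(0,1]$ we have
\[
  y^a\ge y+\eta\,y\ln\frac1y
  \qquad\text{and}\qquad
  y\ln\frac1y=\int_0^1\frac{\min\{y,\theta\}-\theta y}{\theta}\,d\theta,
\]
and the integrand is nonnegative. In a no-instance, we restrict the integral to $[1/b,1]$ and
apply Lemma~\ref{lem:loads}. This gives $\sum_Sy_S^a\ge\tau(1+\eta(1-\xi/2))$. The ratio
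between the two cases is therefore at least
\[
  1+\frac{\eta(1-\xi/2)}{1+\lambda D^\eta}.
\]
As $a\to1$, we have $\lambda D^\eta\to0$. So for $a$ close to $1$, the ratio exceeds
$1+(1-\xi)\eta/a=1+(1-\xi)(1/a-1)$. This proves (ii).
\end{proof}

\section{Relation to the Cable-Trench Problem}\label{sec:ct}

The Steiner version of the \textsc{Cable-Trench Problem} is the uniform cost-distance problem
in which all terminals have the same weight $w$; see~\cite{Perner}. An edge with $n\ge1$
terminals below it costs $c(e)(1+wn)$. This cost is not regular, but for fixed $w>0$ a single
grouping step suffices. Let $H_n$ be the $n$-th harmonic number and put
\[
  \rho(w):=\max_{n\ge1}\frac{H_n+wn}{1+wn}.
\]

\begin{proposition}[Cable-Trench trees]
For all fixed $w,\eps>0$, the Steiner version of the Cable-Trench Problem has a deterministic
polynomial-time $(\rho(w)+\eps)$-approximation.
\end{proposition}
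\begin{proof}
Apply Lemma~\ref{lem:local} with the terminals as items, with $R=\{r\}$, and with
$g_e(n)=c(e)(1+wn)$ for $n>0$. The paths form a flow of cost at most $(1+\delta)\Phi^*$. By
definition, $\varphi_e(n)\le\rho(w)g_e(n)$.

Cut a depth-first order of the terminals of $A^*$ into blocks of size at most $k$ at a random
offset, and let every block follow $A^*$ to the root. An edge with $n$ terminals below it is
used by at most $1+n/k$ blocks in expectation. Its expected potential is thus at most
$\rho(w)c(e)(1+n/k+wn)$. Hence $\Phi^*\le\rho(w)(1+1/(kw))\OPT$. It remains to choose $k$
large and $\delta$ small.
\end{proof}

The function $\rho$ is nonincreasing, with $\rho(1)=73/60$, $\rho(1/2)=41/30$, and
$\rho(1/5)<1.664$. Perner's reduction from general weights to equal weights produces values of
$w$ that tend to zero, so these factors do not carry over to all uniform cost-distance
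instances.

\section{Conclusion}

For regular costs, single-sink buy-at-bulk splits into covering problems with groups of
bounded size, at an arbitrarily small loss. Local search on these problems gives the factor
$\Gamma(f)+\eps$. Unless $\mathrm P=\mathrm{NP}$, no smaller constant holds for all networks
of bounded asymmetry. For power costs the threshold is $1/a$.

Two questions remain. In undirected graphs we know the threshold only to first order near
$a=1$, and Theorem~\ref{thm:power} shows that it lies below $1/a$ for small $a$. It would
also be interesting to handle costs with long constant or linear ranges, such as $1+x$ and
$\min\{x,1\}$. There, Lemma~\ref{lem:sum} fails, and groups of bounded size no longer span
the gap between two cheap cores.

\section*{Use of generative AI}

This paper, including its proofs, was written by an AI model. It has not been reviewed by a
human.

\appendix
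\section{Constructing the hard set systems}\label{app:sets}

We use Label Cover in the following form, which results from the PCP theorem and parallel
repetition~\cite{Raz} applied to 3SAT-5~\cite{Feige}. An instance consists of a biregular
bipartite graph with sides $U$ and $U'$, alphabets $\Sigma$ and $\Sigma'$, and a surjection
$\pi_{uv}:\Sigma\to\Sigma'$ for every edge $uv$ with $u\in U$. A labeling satisfies $uv$ if
$\pi_{uv}$ maps the label of $u$ to the label of $v$. For every $\zeta>0$, it is NP-hard to
decide whether all edges or at most a fraction $\zeta$ of them can be satisfied, even if the
degrees and alphabets are bounded in terms of $\zeta$.

\begin{proof}[of Lemma~\ref{lem:sets}]
Choose an integer $h\ge2$ with $(1-1/h)^{hz}\ge\ee^{-z}-\eps/3$ for all $z\in[0,b]$. Set
$M=3hb/\eps$ and $\zeta=\eps/(3h^2M^2)$.

The elements are the tuples $(v,u_1,\dots,u_h,\chi)$, where $v\in U'$, the $u_i$ are neighbors
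of $v$ with repetition allowed, and $\chi:\Sigma'\to\{1,\dots,h\}$. For $u\in U$ and
$\sigma\in\Sigma$, the set $S_{u,\sigma}$ contains this element if $u$ is adjacent to $v$ and
$u_i=u$ for $i=\chi(\pi_{uv}(\sigma))$. By biregularity, every set contains a fraction $1/|U|$
of the elements, so $\tau=|U|$. The set size is bounded by a constant. Every element lies in
at most $h|\Sigma|$ sets, and by surjectivity in at least one.

Suppose that a labeling $\sigma(\cdot)$ satisfies all edges. An element lies in
$S_{u,\sigma(u)}$ exactly when $u=u_i$ for $i=\chi(\sigma(v))$. So these $\tau$ sets form a
partition.

Now suppose that at most a fraction $\zeta$ of the edges can be satisfied. Consider $z\tau$
sets with $z\le b$, and let $\Sigma_u$ consist of the labels $\sigma$ for which $S_{u,\sigma}$
is chosen. Take a uniformly random element and put $P_i=\pi_{u_iv}(\Sigma_{u_i})$. Each $u_i$
is uniform in $U$, so $\E|\Sigma_{u_i}|=z$. Hence the probability that some $|\Sigma_{u_i}|$
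exceeds $M$ is at most $hb/M=\eps/3$.

For $i\ne i'$, let $p$ be the probability that $|\Sigma_{u_i}|,|\Sigma_{u_{i'}}|\le M$ and
$P_i\cap P_{i'}\ne\emptyset$. Label each $u\in U$ by a random member of $\Sigma_u$. Label each
$v\in U'$ by choosing a random neighbor $u'$ and projecting an independent random member of
$\Sigma_{u'}$. Empty lists yield arbitrary labels. In expectation this satisfies at least a
fraction $p/M^2$ of the edges, so $p\le M^2\zeta$. By a union bound, the sets
$P_1,\dots,P_h$ are pairwise disjoint except with probability $2\eps/3$.

The element is uncovered exactly when $\chi$ avoids the value $i$ on $P_i$ for every $i$. If
the $P_i$ are disjoint, this happens with probability at least
$(1-1/h)^{\sum_i|\Sigma_{u_i}|}$ over $\chi$. By Jensen's inequality, the uncovered fraction
is at least $(1-1/h)^{hz}-2\eps/3\ge\ee^{-z}-\eps$.
\end{proof}

\end{document}
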